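# Unitary processes with three slots have no complete circuit calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Intuitionistic Unitary Linear Logic (IULL) and routed circuits both build higher-order quantum processes by checking a discrete skeleton and filling it with freely chosen gates. We prove that no sound calculus of this kind expresses all unitary processes with three slots, even if it has countably many rules and arbitrary complex constants. For two slots such a calculus exists. In particular, the completeness conjecture for routed circuits is false, even approximately. The obstruction is arithmetic: a quantum version of the Lugano process encodes arbitrary polynomial equations, and every nearby process encodes a solution of the same equations. The method also disproves the Lorenz–Barrett hypothesis on causal decompositions.

## 1. The problem and the results

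Hilbert spaces are finite-dimensional and have fixed orthonormal bases. Identity tensor factors are omitted. The orthogonal projection onto a subspace $L$ is written $[L]$.

A *field* means a subfield $\Bbbk\subseteq\mathbb C$ that contains $i$ and is closed under conjugation. A map is *defined over* $\Bbbk$ if its matrix entries lie in $\Bbbk$. A subspace is defined over $\Bbbk$ if it has a basis with coordinates in $\Bbbk$.

A trilinear map
$$s:\operatorname{End}(D)^3\longrightarrow\operatorname{End}(P)$$
is **unitarity-preserving** if it sends triples of unitaries to unitaries. This is the semantics of the corresponding type in IULL [1]. It is a **unitary process** if this remains true when each argument also acts on its own arbitrary ancilla [2].

**Definition.** A *template* is a family of trilinear maps parametrised by a product $U(n_1)\times\cdots\times U(n_r)$, whose entries are polynomials in the entries of the parameters and their conjugates. It is *sound* if all its values are unitarity-preserving. It is defined over $\Bbbk$ if the coefficients lie in $\Bbbk$. A **circuit calculus** is a countable collection of sound templates. It *expresses* their values.

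A template models one derivation or diagram with its gates left unspecified. The definition places no restriction on feedback, direct sums, constants, intermediate types, or the criterion that accepts a diagram.

### Previous results

* Every two-slot unitary process is a direct sum of two unitary circuits with holes, one for each order (Barrett–Lorenz–Oreshkov [3]; Yokojima–Quintino–Soeda–Murao [4]). So two slots admit a complete circuit calculus.
* Lamiroy, Valiron and Vilmart [1] prove that IULL is sound and expresses the quantum switch and the Grenoble process. They state that it misses the Lugano process [2,5], and propose refining the logic to classify indefinite causal orders.
* The routed circuits of Vanrietvelde, Ormrod, Kristjánsson and Barrett [6] do express the Lugano process. They also cover all quantum circuits with quantum control of causal order [7]. It is conjectured in [6] that **every unitary process is a fleshing out of a valid routed graph**.
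* Lorenz and Barrett [8] hypothesised that **every multipartite unitary has a causally faithful extended circuit decomposition**. They proved this for several classes, including unitaries with three inputs and three outputs.

I know of no earlier refutation of either conjecture. I had no literature access, and references other than [1] are cited from memory.

### New results

**Theorem 1 (Arithmetic universality).** Let $Z\subseteq\mathbb C^r$ be the zero set of finitely many integer polynomials, and let $z\in Z$. There is a three-slot unitary process $s_z$ with the following property. For every field $\Bbbk$, if $s_z$ is a limit of unitarity-preserving maps defined over $\Bbbk$, then $z$ is a limit of points of $Z\cap\Bbbk^r$.

**Theorem 2 (No complete calculus).**

1. Every circuit calculus fails to express some three-slot unitary process.
2. If its templates are defined over one finitely generated field, that process can be chosen at positive distance from everything the calculus expresses.
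3. There is an explicit three-slot unitary process, with $\dim D=990$ and entries in $\mathbb Q(\sqrt5)$, at positive distance from the values of all sound templates defined over $\mathbb Q(i)$.

Distances are between maps of the same dimensions, in any norm. There is no bound on the size of the approximating circuits.

**Corollary 3.** The routed-circuit conjecture is false, even if arbitrarily good approximation is accepted. No sound extension of IULL by countably many rules and constants, with polynomial semantics and freely chosen gate parameters, expresses all unitary processes.

**Theorem 4.** There is an explicit unitary on one qutrit and 186 qubits that has no causally faithful extended circuit decomposition.

**Scope.** These results concern unitary decompositions, in which the input and output of the process are the whole input and output of the circuit. They do not exclude simulation by a larger process whose ancillas are prepared and then discarded. They also do not exclude languages whose typing rules impose equations on continuous parameters.

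The proof encodes equations in configurations of subspaces (§2) and configurations in processes (§3). The main step recovers a configuration from *every* nearby process (§§4–6).

## 2. Configurations

Let $R=\mathbb C^3$. A *ray* is a one-dimensional subspace. A *frame* consists of four rays, no three coplanar. A **configuration** is a set
$$\mathcal L=\{0,R\}\cup\mathcal V\cup\{v^\perp:v\in\mathcal V\},$$
where $\mathcal V$ is a finite set of rays that contains a frame and in which each ray is orthogonal to at least three others. Thus each plane of $\mathcal L$ contains at least three rays of $\mathcal L$, and each ray lies in at least three planes.

A **realisation** of $\mathcal L$ is a map $\xi$ from $\mathcal L$ to subspaces of $R$ that preserves dimensions and inclusions. Call $\mathcal L$ **$\Bbbk$-approximable** if its identity realisation is a limit of realisations defined over $\Bbbk$.

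**Lemma 5.**

(a) For $Z,z$ as in Theorem 1, there is a configuration that is $\Bbbk$-approximable only if $z$ lies in the closure of $Z\cap\Bbbk^r$.

(b) There is a configuration with 44 elements and coordinates in $\mathbb Q(\sqrt5)$ that is $\Bbbk$-approximable only if $\sqrt5\in\Bbbk$.

Part (a) uses von Staudt's classical construction, which also underlies Mnëv's universality theorem. Part (b) uses the pentagon argument familiar from Perles's irrational configuration.

*Proof.* (a) Write each equation as $f^+=f^-$, with nonnegative integer coefficients. Let $N\subset\mathbb C$ be a finite set containing $0$, $1$, the coordinates of $z$, and every intermediate result in evaluating the $f^\pm(z)$ by additions and multiplications.

View rays and planes as projective points and lines. Take the affine points $N\times N$, the points at infinity in the horizontal, vertical and diagonal directions, and all lines through two of these points.

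These subspaces belong to a configuration. Indeed, the 13 rays spanned by nonzero vectors of $\{0,\pm1\}^3$ (the Yu–Oh rays) are each orthogonal to at least three others. For each chosen point, and for the normal of each chosen line, put into $\mathcal V$ a unitary image of these 13 rays that contains it.

Let $\xi$ be a realisation over $\Bbbk$ close to the identity. After a projective transformation over $\Bbbk$, also close to the identity, it fixes $(0,0)$, $(1,1)$, and the horizontal and vertical directions. It then fixes the line at infinity, the diagonal, and their intersection. It preserves horizontal and vertical alignment, so
$$\xi(a,b)=(\theta(a),\theta(b))$$
for a map $\theta:N\to\Bbbk$ close to the inclusion, with $\theta(0)=0$ and $\theta(1)=1$.

The points $(a,0)$ and $(a+b,b)$ are collinear with the diagonal direction. The points $(0,0),(1,a),(b,ab)$ are collinear. Hence $\theta$ preserves all sums and products that stay in $N$. So $\theta(z)$ is a point of $Z\cap\Bbbk^r$ close to $z$.

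(b) Put $\varphi=(1+\sqrt5)/2$. Let $\mathcal V$ consist of the following axes of a regular icosahedron:

* six vertex axes, the cyclic permutations of $(0,1,\pm\varphi)$;
* fifteen edge axes, the cyclic permutations of $(1,0,0)$ and of $(1,\pm\varphi^2,\pm\varphi)$, with independent signs.

The ray $(1,0,0)$ is orthogonal to exactly two axes of each kind. By symmetry, so is every edge axis. Thus the fifteen planes normal to edge axes are the planes spanned by the fifteen pairs of vertex axes. In particular, each vertex axis is orthogonal to five edge axes, and no three vertex axes are coplanar. We obtain a configuration with $2+21+21$ elements.

Fix a vertex axis $v$ and use $v^\perp$ as the line at infinity. The other vertex axes form a regular pentagon $p_0,\dots,p_4$, whose sides and diagonals belong to $\mathcal L$. Each side is parallel to a diagonal. Their common direction is that of an edge of the icosahedron, and every such direction is an edge axis. A nearby realisation over $\Bbbk$ therefore gives a pentagon with the same parallelisms.

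Choose affine coordinates over $\Bbbk$ with $p_0=(0,0)$, $p_1=(1,0)$ and $p_4=(0,1)$. From $p_0p_1\parallel p_4p_2$ and $p_0p_4\parallel p_1p_3$ we get $p_2=(x,1)$ and $p_3=(1,y)$. Then $p_2p_3\parallel p_1p_4$ gives $x=y$, and $p_1p_2\parallel p_0p_3$ gives $x^2-x=1$. Hence $\sqrt5\in\Bbbk$. ∎

## 3. The Lugano process over a lattice of subspaces

In the Lugano process, three parties output bits $a,b,c$ and receive
$$\neg b\wedge c,\qquad \neg c\wedge a,\qquad \neg a\wedge b.$$
We interpret these formulas in the lattice of subspaces of $R$.

Let $\mathcal L$ be a configuration with $m$ elements. Put $d=m(m+1)/2$ and $D=\mathbb C^d$. Label each basis vector $|a\rangle$ by a subspace $L_a\in\mathcal L$, using the $j$-th element exactly $j$ times. For $o=(a,b,c)$ define
$$q_1(o)=[L_b^\perp\cap L_c],\qquad q_2(o)=[L_c^\perp\cap L_a],\qquad q_3(o)=[L_a^\perp\cap L_b].$$
These projections are mutually orthogonal. Put $q_0=1-q_1-q_2-q_3$.

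Let $P=R\otimes D_1\otimes D_2\otimes D_3$, where the $D_k$ are copies of $D$. Let $T_k$ be the cyclic shift $T$ on $D_k$, and let $T_0=1$. Define
$$Q_k=\sum_o q_k(o)\otimes|o\rangle\langle o|,\qquad
s_{\mathcal L}(V_1,V_2,V_3)=\sum_{k=0}^3Q_k\,(V_1\otimes V_2\otimes V_3)\,T_k.\tag{1}$$

**Proposition 6.** The map $s_{\mathcal L}$ is a unitary process.

*Proof.* Let each $V_k$ be a unitary on $D_k$ and its own ancilla. Put $W_k=V_kT_kV_k^*$. Then (1) equals
$$\Big(Q_0+\sum_{k=1}^3Q_kW_k\Big)(V_1\otimes V_2\otimes V_3).$$
For $k\geq1$, the projection $Q_k$ acts trivially on $D_k$ and on the ancillas, so it commutes with $W_k$. The $Q_k$ are orthogonal and sum to $1$. The bracket is therefore a direct sum of unitaries. ∎

Our main technical result is the following.

**Theorem 7 (Rigidity).** If $s_{\mathcal L}$ is a limit of unitarity-preserving maps defined over $\Bbbk$, then $\mathcal L$ is $\Bbbk$-approximable.

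## 4. Identities satisfied by all nearby maps

**Lemma 8.** Unitary processes form an open subset of the unitarity-preserving maps.

*Proof.* We may assume $d\geq2$. First let $f:M_d\to M_N$ be a linear map that preserves unitaries, and put $J=f(1)^*f(\cdot)$. For Hermitian $h$, expand the unitarity of $J(e^{ith})$ to second order in $t$. This gives $J(h)^*=J(h)$ and $J(h^2)=J(h)^2$.

By the Jacobson–Rickart–Kadison theorem [9], such a map on $M_d$ is a direct sum of a $*$-homomorphism and a $*$-antihomomorphism. Consequently
$$\epsilon(f)=\|J(e_{11})J(e_{12})-J(e_{12})\|$$
is $0$ if the second summand is absent and $1$ otherwise. In the first case, $f\otimes\mathrm{id}$ preserves unitaries. In the second it does not, because the partial transpose of the swap is not unitary.

For trilinear $s$, let $\epsilon_k(s)$ be this invariant in slot $k$, with identities in the other slots. It is locally constant and vanishes on unitary processes.

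Conversely, suppose all three invariants vanish, and add ancillas one slot at a time. At slot $k$, fix unitary arguments in the other slots, including any ancillas already added. The resulting one-slot map preserves unitaries. Its invariant depends continuously on the fixed arguments, which range over a connected group, and it vanishes at the identities. So it always vanishes, and slot $k$ also accepts an ancilla. ∎

Now let $s$ be a unitary process. Write
$$s(V_1,V_2,V_3)=\sum_{i,o}u_{io}\prod_k\langle o_k|V_k|i_k\rangle.$$
Inserting a swap with an ancilla $O_k\cong D$ into each slot shows that
$$U=\sum_{i,o}u_{io}\otimes|i\rangle\langle o|$$
is unitary on $P\otimes O_1\otimes O_2\otimes O_3$. The maps
$$\pi_k(x)=U^*x_{O_k}U\qquad(x\in M_d)$$
are therefore unital $*$-homomorphisms with commuting ranges.

Call a linear functional $\lambda$ on $M_d$ *centred* if $\lambda(1)=0$. Write $\lambda^{(k)}$ for its application to the factor $O_k$. An operator acts trivially on $O_k$ exactly when every centred $\lambda^{(k)}$ annihilates it.

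The next lemma is a form of the standard linear constraints on process matrices. Related identities underlie [3,4].

**Lemma 9.** The operator $\pi_k(x)$ acts trivially on $O_k$. For $j\ne k$ and centred $\lambda,\mu$,
$$\mu^{(k)}(\pi_j(x))\;\lambda^{(j)}(\pi_k(y))=0.\tag{2}$$

*Proof.* Insert unitary dilations of three channels $\Lambda_k$. Take the expectation of $s(V)^*s(V)=1$ in their ancilla states. This gives
$$\sum_{i,o,i',o'}u_{i'o'}^*u_{io}\prod_k c_k(i'_k,o'_k;i_k,o_k)=1,\tag{3}$$
where $c_k(i',o';i,o)=\langle o|\Lambda_k(|i\rangle\langle i'|)|o'\rangle$.

These arrays are exactly the positive semidefinite matrices satisfying $\sum_oc_k(i',o;i,o)=\delta_{i'i}$. One of them is positive definite, so their complex affine hull consists of all arrays with this normalisation. By multilinearity, whenever $\sum_oc_k(i',o;i,o)=\nu_k\delta_{i'i}$, the left side of (3) equals $\nu_1\nu_2\nu_3$.

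For $k$ in a nonempty set $S$ of slots, take $c_k=(x_k)_{i'i}\lambda_k(|o'\rangle\langle o|)$ with $\lambda_k$ centred. Then $\nu_k=0$. In the remaining slots take $x_k=1$ and arbitrary functionals. We obtain
$$\Big(\bigotimes_{k\in S}\lambda_k^{(k)}\Big)\Big(\prod_{k\in S}\pi_k(x_k)\Big)=0.$$
The case $|S|=1$ is the first claim. Given that claim, the case $S=\{j,k\}$ factors as (2). ∎

For $s_{\mathcal L}$ we have $u_{io}=\sum_kq_k(o)\otimes|o\rangle\langle i|T_k$, and hence
$$\pi_k(x)=x_{D_k}+\sum_oq_k(o)\otimes(T^*xT-x)_{D_k}\otimes|o\rangle\langle o|_{O_1O_2O_3}.\tag{4}$$
Let $x_0=\operatorname{diag}(1,\omega,\dots,\omega^{d-1})$, where $\omega=e^{2\pi i/d}$. Then $T^*x_0T-x_0$ is invertible.

## 5. Rigidity of an intersection

For $X\subseteq R\otimes E$ and $Y\subseteq R\otimes E'$, put
$$X\wedge Y=(X\otimes E')\cap(Y\otimes E)\subseteq R\otimes E\otimes E'.$$

**Lemma 10.** Let $\mathcal L$ be a configuration. Let $E=\bigoplus_{L\in\mathcal L}E_L$ and $E'=\bigoplus_{L\in\mathcal L}E'_L$ be orthogonal sums of nonzero spaces. Put
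$$X_0=\bigoplus_L L\otimes E_L,\qquad Y_0=\bigoplus_L L\otimes E'_L.$$
Suppose $(X,Y)\to(X_0,Y_0)$ with $\dim X\wedge Y\geq\dim X_0\wedge Y_0$. Then eventually
$$X=(1\otimes g)\bigoplus_L\xi(L)\otimes E_L,\tag{5}$$
where $g$ is invertible and $\xi$ is a realisation tending to the identity.

If the dimensions of the $E_L$ are distinct and $X$ is defined over $\Bbbk$, then $\xi$ is defined over $\Bbbk$.

*Proof.* **Step 1: a linear statement.** Let $L,M\in\mathcal L$, and let $\psi:L\to R/M$ be linear with
$$\psi(L\cap K)\subseteq(M+K)/M\qquad\text{for every }K\in\mathcal L.\tag{6}$$
We claim that $\psi$ is a scalar multiple of the canonical map $\kappa:L\to R/M$.

Taking $K=M$ and $K=L$ shows that $\psi=\tau\kappa$ for an endomorphism $\tau$ of $N=(L+M)/M$. If $\dim N\leq1$, we are done. Otherwise there are three cases:

* If $\dim N=\dim L=2$, three rays of $\mathcal L$ in $L$ give three distinct eigenlines of $\tau$.
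* If $L=R$ and $M$ is a ray, three planes of $\mathcal L$ containing $M$ give three distinct eigenlines.
* If $L=R$ and $M=0$, a frame gives four eigenlines in general position.

In each case $\tau$ is scalar.

**Step 2: coordinates.** Choose orthonormal bases $(e_b)$ and $(e'_c)$ adapted to the decompositions, with labels $L(b)$ and $L'(c)$. A subspace near $X_0$ is the graph of a map $\phi:X_0\to X_0^\perp$, with blocks
$$\phi_{b'b}:L(b)\to R/L(b').$$
In the space of such maps, consider two subspaces:

* $\mathcal G$, where every block is a multiple of the canonical map;
* $\mathcal S$, where $\phi$ is block diagonal and $\phi_{bb}$ depends only on $L(b)$.

Choose a complement $\mathcal N$ of $\mathcal G+\mathcal S$. The space $\mathcal G$ is the tangent space to the orbit of $X_0$ under $1\otimes GL(E)$. By the submersion theorem, after applying an element of $GL(E)$ tending to $1$, we may assume that $\phi\in\mathcal S\oplus\mathcal N$ and $\phi\to0$.

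Do the same for $Y$, with coordinate $\chi\in\mathcal S'\oplus\mathcal N'$. These changes preserve $\dim X\wedge Y$. Write $(\phi,\chi)=\sigma+\nu$, with $\sigma\in\mathcal S\oplus\mathcal S'$ and $\nu\in\mathcal N\oplus\mathcal N'$.

**Step 3: the component $\nu$ vanishes.** The space $X\wedge Y$ is isomorphic to the kernel of
$$\Theta:(X_0\otimes E')\oplus(Y_0\otimes E)\to R\otimes E\otimes E',\qquad
(x,y)\mapsto x+\phi x-y-\chi y.$$
Let $\Theta_0$ be its value at the origin. Split the domain as $\ker\Theta_0\oplus(\ker\Theta_0)^\perp$ and the codomain as $(\operatorname{ran}\Theta_0)^\perp\oplus\operatorname{ran}\Theta_0$. The block $\Theta_{22}$ is invertible near the origin. The Schur complement
$$\Sigma(\sigma,\nu)=\Theta_{11}-\Theta_{12}\Theta_{22}^{-1}\Theta_{21}$$
is a smooth family of maps
$$\bigoplus_{b,c}\big(L(b)\cap L'(c)\big)\longrightarrow\bigoplus_{b,c}R/\big(L(b)+L'(c)\big).$$
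Since $\dim\ker\Theta=\dim\ker\Sigma$, our hypothesis says that $\Sigma=0$.

Call a map between these two sums *uniform* if it is block diagonal and its $(b,c)$ block depends only on the labels. Let $\overline\Sigma$ be $\Sigma$ modulo the linear space of uniform maps. When $\nu=0$, the map $\Theta$ splits into blocks that depend only on the labels. Therefore
$$\overline\Sigma(\sigma,0)=0\quad\text{for all small }\sigma.\tag{7}$$

We claim that $\partial_\nu\overline\Sigma(0,0)$ is injective. The linear part of $\Sigma$ is $\Theta_{11}$, which is induced by $\phi\otimes1-\chi\otimes1$. Suppose this map is uniform.

For $b'\ne b$, its block from $(b,c)$ to $(b',c)$ vanishes for every $c$. Thus $\phi_{b'b}$ satisfies (6) and is a multiple of the canonical map. If $L(b)=L(b')$, compare the diagonal blocks at $(b,c)$ and $(b',c)$. The terms $\chi_{cc}$ cancel, so $\phi_{bb}-\phi_{b'b'}$ satisfies (6) with $L=M$ and is zero.

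Hence $\phi\in\mathcal G+\mathcal S$, and symmetrically for $\chi$. This proves the claim.

By (7), $\overline\Sigma(\sigma,\nu)=H(\sigma,\nu)\nu$, where
$$H(\sigma,\nu)=\int_0^1\partial_\nu\overline\Sigma(\sigma,t\nu)\,dt.$$
The map $H$ is injective near the origin. So $\Sigma=0$ forces $\nu=0$.

**Step 4: inclusions.** We now have (5), and a similar expression for $Y$ with subspaces $\eta(K)\to K$. Thus
$$\dim X\wedge Y=\sum_{L,K}\dim(\xi(L)\cap\eta(K))\,\dim E_L\,\dim E'_K.$$
By semicontinuity, each intersection has dimension at most $\dim(L\cap K)$. The hypothesis forces equality in every term. Taking $K=L$ gives $\xi=\eta$. Taking $L\subseteq K$ then gives $\xi(L)\subseteq\xi(K)$.

**Step 5: the field of definition.** For every subspace $K\subseteq R$, equation (5) gives
$$\dim\{e\in E:K\otimes e\subseteq X\}=\sum_{L:\ \xi(L)\supseteq K}\dim E_L.$$
By downward induction on $\dim K$, the left side determines the subspaces $\xi(L)$ and their multiplicities $\dim E_L$. These subspaces are distinct because $\xi$ is near the identity.

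An automorphism of $\mathbb C$ fixing $\Bbbk$ preserves $X$. It therefore permutes the $\xi(L)$ and preserves multiplicities. The multiplicities are distinct, so it fixes each $\xi(L)$. The fixed field of $\operatorname{Aut}(\mathbb C/\Bbbk)$ is $\Bbbk$, so the reduced echelon basis of each $\xi(L)$ has entries in $\Bbbk$. ∎

## 6. Proof of the rigidity theorem

Let $s\to s_{\mathcal L}$ be a sequence of unitarity-preserving maps defined over $\Bbbk$. We discard finitely many terms when needed. By Lemma 8, we may assume that $s$ is a unitary process. The *base value* of an object is its value for $s_{\mathcal L}$.

Fix indices $a_0,a_1$ with $L_{a_0}=0$ and $L_{a_1}=R$.

### Step 1: recover three projections

For distinct $j,k,l$, consider the operators $\lambda^{(k)}(\pi_j(x))$ with $\lambda$ centred. They act on $P\otimes O_l$ and form a set closed under adjoints. Let $N_{jk}$ be the sum of their ranges. By (2), $N_{jk}\perp N_{kj}$.

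At the base,
$$N_{12}=\bigoplus_cL_c\otimes D^{\otimes3}\otimes|c\rangle,\qquad
N_{21}=\bigoplus_cL_c^\perp\otimes D^{\otimes3}\otimes|c\rangle.$$
The inclusions $\subseteq$ follow from (4). For equality, use $x_0$ and let $\lambda$ be the difference of the diagonal entries at $a_0$ and $a_1$. The same holds cyclically.

Ranks cannot decrease under small perturbations. Hence, for nearby $s$, the orthogonal spaces $N_{jk}$ and $N_{kj}$ remain complementary, keep their dimensions, and converge to their base values. Define
$$A=[N_{23}],\qquad B=[N_{31}],\qquad C=[N_{12}].$$
They act on $P\otimes O_1$, $P\otimes O_2$ and $P\otimes O_3$, respectively, and are defined over $\Bbbk$. Each has base value $\sum_a[L_a]\otimes|a\rangle\langle a|$. Write $\bar B=1-B$, and similarly for $A$ and $C$.

The linear maps
$$y\mapsto ByB,\qquad y\mapsto BCyB\qquad(y\in\operatorname{End}P)\tag{8}$$
are injective. Indeed, at the base their diagonal block at $b=c=a_1$ returns $y$, and injectivity is an open condition.

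### Step 2: recover a matrix algebra for each slot

The operator $\pi_1(x)$ commutes with $\pi_2(y)$ and acts trivially on $O_1$. So it commutes with every $\lambda^{(1)}(\pi_2(y))$, and therefore with $\bar C=[N_{21}]$. By (2), $\pi_1(x)\bar C$ acts trivially on $O_2$. Likewise, $\pi_1(x)$ commutes with $B$, and $\pi_1(x)B$ acts trivially on $O_3$. Put
$$\beta(x)=\pi_1(x)B\in\operatorname{End}(P\otimes O_2),\qquad
\gamma(x)=\pi_1(x)\bar C\in\operatorname{End}(P\otimes O_3).$$
Both maps preserve adjoints, and
$$\beta(x)\bar C=B\gamma(x).\tag{9}$$

Take the diagonal block at $a_0$ in $O_3$. The block $\bar C_{a_0a_0}$ tends to $1_P$, so it is invertible. We obtain
$$\beta(x)=Bt_1(x),\qquad
t_1(x):=\gamma(x)_{a_0a_0}(\bar C_{a_0a_0})^{-1}\in\operatorname{End}P.$$
The linear map $t_1$ is defined over $\Bbbk$. By (4), it tends to $x\mapsto x_{D_1}$.

Since $\beta$ preserves adjoints, $Bt_1(x^*)=t_1(x)^*B$. Multiplying by $B$ on both sides and using (8) gives $t_1(x^*)=t_1(x)^*$. It follows that $t_1$ commutes with $B$. Moreover,
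$$Bt_1(xy)=\pi_1(x)\pi_1(y)B=Bt_1(x)t_1(y),\qquad Bt_1(1)=B.$$
By (8), $t_1$ is a unital $*$-homomorphism.

Equation (9) now reads $B(t_1(x)\bar C-\gamma(x))=0$. The bracket acts trivially on $O_2$, and $B_{a_1a_1}$ is invertible. So $\gamma(x)=t_1(x)\bar C$. Taking adjoints shows that $t_1$ also commutes with $C$.

Thus $\Delta_1(x):=\pi_1(x)-t_1(x)$ satisfies
$$B\Delta_1(x)=\Delta_1(x)B=\bar C\Delta_1(x)=\Delta_1(x)\bar C=0.\tag{10}$$
Cyclically, we obtain $t_2$, commuting with $C$ and $A$, and $t_3$, commuting with $A$ and $B$. In particular, $C\pi_2(y)=Ct_2(y)$.

### Step 3: recover the tensor factorisation of $P$

Multiply $[\pi_1(x),\pi_2(y)]=0$ by $C$. Since $C$ commutes with $\pi_1$, $t_1$ and $t_2$, we get
$$0=C[\pi_1(x),t_2(y)]=C[t_1(x),t_2(y)]+[\Delta_1(x),t_2(y)].$$
Multiply by $B$ on both sides. The last term vanishes by (10), leaving $BC[t_1(x),t_2(y)]B=0$. By (8), $t_1$ and $t_2$ commute. The other pairs commute by symmetry.

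The $t_k$ therefore combine into a unital homomorphism
$$t:\operatorname{End}(D^{\otimes3})\to\operatorname{End}P,$$
tending to $t^0(x)=1_R\otimes x$. Using matrix units, put
$$S=\sum_jt(e_{j1})\,t^0(e_{1j}).$$
Then $S$ is defined over $\Bbbk$, tends to $1$, and satisfies $t(x)S=St^0(x)$.

Consequently $S^{-1}\bar BS$ acts trivially on $D_1,D_3$, and $S^{-1}CS$ acts trivially on $D_1,D_2$. After removing these factors, their ranges are subspaces
$$X\subseteq R\otimes E,\quad E=D_2\otimes O_2,\qquad\quad
Y\subseteq R\otimes E',\quad E'=D_3\otimes O_3.$$
They are defined over $\Bbbk$. They tend to the spaces $X_0,Y_0$ of Lemma 10, with
$$E_L=D_2\otimes\operatorname{span}\{|b\rangle:L_b^\perp=L\},\qquad
E'_L=D_3\otimes\operatorname{span}\{|c\rangle:L_c=L\}.$$
The dimensions of the $E_L$ are distinct by construction.

### Step 4: the intersection cannot shrink

By (10), the range of $\Delta_1(x_0)$ lies in $\operatorname{ran}\bar B\cap\operatorname{ran}C$. Inside $P\otimes O_1\otimes O_2\otimes O_3$, this intersection has dimension $d^2\dim X\wedge Y$, with the factor $d^2$ coming from $D_1\otimes O_1$.

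At the base, (4) shows that the range of $\Delta_1(x_0)$ is the whole intersection. By semicontinuity of rank,
$$d^2\dim X\wedge Y\ \geq\ \operatorname{rank}\Delta_1(x_0)\ \geq\ d^2\dim X_0\wedge Y_0.$$
Lemma 10 now supplies realisations over $\Bbbk$ tending to the identity. This proves Theorem 7. ∎

## 7. Consequences for circuit calculi

**Proof of Theorem 1.** Take $\mathcal L$ from Lemma 5(a), put $s_z=s_{\mathcal L}$, and apply Proposition 6 and Theorem 7. ∎

**Proof of Theorem 2.** Unitaries defined over $\mathbb Q(i)$ are dense in $U(n)$: apply the Cayley transform to Hermitian matrices over $\mathbb Q(i)$. Therefore:

> (∗) Every value of a sound template defined over $\Bbbk$ is a limit of unitarity-preserving maps defined over $\Bbbk$.

We use Faltings's theorem in the following form [10]: a smooth projective curve of genus at least two over a finitely generated extension of $\mathbb Q$ has finitely many points over that field. Apply it to the Fermat quartic, of genus three, with affine part
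$$Z=\{(x,y):x^4+y^4=1\}.$$

Each template $\tau_j$ of the calculus is defined over a finitely generated field $\Bbbk_j$. Since $Z$ is uncountable, we can choose $z\in Z\setminus\bigcup_j\Bbbk_j^2$. If $s_z$ were a value of $\tau_j$, then (∗) and Theorem 1 would put $z$ in the closure of the finite set $Z\cap\Bbbk_j^2$. This is impossible, which proves part 1.

If one finitely generated field serves for all templates, the same argument applies to every limit of their values. This proves part 2.

For part 3, use the icosahedral configuration. Here $d=44\cdot45/2=990$. Since $\sqrt5\notin\mathbb Q(i)$, the claim follows from Lemma 5(b), Theorem 7 and (∗). This part does not need Faltings's theorem. ∎

The same conclusions hold for every number $n\geq3$ of slots. Use the process $s(V_1V_4\cdots V_n,V_2,V_3)$. Inserting identities in the extra slots turns any sound template into a sound three-slot template over the same field. By [3,4], three is the exact threshold.

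**Proof of Corollary 3.** We recall what is needed from [6]. Each wire of a routed graph is a direct sum of sectors. Each node has branches, whose input and output spaces are sums of products of sectors. A fleshing out puts at each node a direct sum, over its branches, of unitaries or of one-slot unitary processes, and then contracts the wires. The main theorem of [6] says that for a valid graph every such filling gives a unitary process. Validity does not depend on the filling.

By the proof of Lemma 8, a one-slot unitary process has the form $V\mapsto G(V\otimes1)G'$, with $G,G'$ unitary. So a valid graph, with its dimensions and slot positions fixed, is a sound template with integer coefficients. Changes of basis on the external spaces are further unitary parameters. By Theorem 2(3), the icosahedral process is at positive distance from all routed circuits.

In IULL, replace the angles of a derivation by variables, using one variable for equal angles. The denotation is polynomial in the $e^{\pm i\theta}$, with coefficients in $\mathbb Q(i)$. It is a sound template by the Coherence Theorem of [1]. Any extension described in the corollary likewise has countably many derivation shapes, each a sound template. Theorem 2(1) applies. ∎

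In particular, adding the Lugano process, or even every routed circuit, to IULL cannot make it complete.

## 8. Causal decompositions

For a multipartite unitary $U$, an input *does not influence* an output if $U^*xU$ acts trivially on that input for every operator $x$ on that output.

An extended circuit [8] builds $U$ from component unitaries by composition, tensor product and direct sum. The absence of a path from an input to an output guarantees no influence, whatever the components are. The circuit is *causally faithful* if every no-influence relation of $U$ is displayed in this way.

If $U$ has such a decomposition, we can approximate its components over $\mathbb Q(i)$. So $U$ is a limit of unitaries over $\mathbb Q(i)$ that satisfy all its no-influence relations. We construct a unitary for which this fails.

**Proof of Theorem 4.** Let $\mathcal V$ be the 21 icosahedral rays. Of their 210 unordered pairs, 45 are orthogonal and 165 are not. Take as both inputs and outputs:

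* the qutrit $R$;
* a qubit $N_v$ for each ray $v$;
* a qubit $M_e$, with basis $|v\rangle,|w\rangle$, for each non-orthogonal pair $e=\{v,w\}$.

Let $F_v$ be the bit flip on $N_v$. Define
$$h_v=[v]\otimes\bigotimes_{e\ni v}|v\rangle\langle v|_{M_e},\qquad
U=1+\sum_vh_v\otimes(F_v-1).$$
For $v\ne w$, the projections $h_v,h_w$ are orthogonal, either on $R$ or on $M_{\{v,w\}}$. Thus $U$ is unitary. For an operator $x$ on $N_v$,
$$U^*xU=x+h_v\otimes(F_vxF_v-x).$$
So the output $N_v$ is influenced only by $R$, $N_v$, and the $M_e$ with $e\ni v$.

Suppose $U'\to U$, where $U'$ is defined over $\mathbb Q(i)$ and satisfies the no-influence relations of $U$. Put $z_v=U'^*|1\rangle\langle1|_{N_v}U'$. Take its partial expectation in the state $|0\rangle_{N_v}\otimes\bigotimes_{e\ni v}|v\rangle_{M_e}$. This gives a Hermitian operator $k_v$ on $R$, defined over $\mathbb Q(i)$, with $k_v\to[v]$. Let $\xi(v)$ be its top eigenline, so that $\xi(v)\to v$.

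If $v\perp w$, the commuting operators $z_v,z_w$ share only the factor $R$. Hence $k_v$ and $k_w$ commute. Thus $\xi(w)$ is an eigenline of $k_v$. It differs from the top one, so $\xi(w)\perp\xi(v)$. Setting $\xi(v^\perp)=\xi(v)^\perp$ gives a realisation tending to the identity.

Each $v$ is orthogonal to at least three rays. So $k_v$ has three distinct eigenlines in the plane $\xi(v)^\perp$ and is scalar there. Its characteristic polynomial is $(t-\lambda)(t-\mu)^2$ with $\lambda\ne\mu$. The greatest common divisor with its derivative shows that $\mu\in\mathbb Q(i)$, and the trace then gives $\lambda\in\mathbb Q(i)$.

Therefore $\xi$ is defined over $\mathbb Q(i)$. This contradicts Lemma 5(b). ∎
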